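\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[numbers]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\SC}{\mathrm{SC}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\hop}{\mathrm{hop}}
\newcommand{\fav}{\mathrm{top}}
\newcommand{\vd}{\tilde d}
\newcommand{\VM}{\textsc{VirtualMetric}}
\newcommand{\SM}{\textsc{ScaleMatch}}
\newcommand{\RM}{\textsc{RankMatch}}

\title{\bf Constant Distortion for Metric Perfect Matching from Rankings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the metric roommates problem with ordinal information: $n$ agents lie in an unknown metric space, each ranks the others by distance, and they must be split into pairs of small total distance. The best guarantee we know of in this model is the $\Theta(n^{0.585})$ ratio of the greedy algorithm, due to Reingold and Tarjan (1981). We give a deterministic polynomial-time algorithm with constant distortion in every metric space, which settles the asymptotic distortion of the problem. The algorithm turns the rankings into virtual distances, and then computes a matching that is near-optimal for these distances in every region and at every scale. It also applies to bipartite matching. In particular, it assigns agents to capacitated facilities with constant distortion when each agent names her closest facility and each facility ranks the other facilities. With the rankings of the agents alone, distortion $\Omega(\log n)$ is known to be unavoidable.
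\end{abstract}

\section{Introduction}

Splitting a population into pairs of nearby individuals is a basic task in optimization and market design, with applications to sharing rooms, sharing rides and forming teams. When the individuals are points of a metric space, the usual objective is the social cost, which is the sum of the distances within the pairs. Given the distances, an optimal pairing can be found in polynomial time~\citep{Edmonds65}.

People find it much easier to rank potential partners than to put numbers on them. The price of working with rankings is measured by the \emph{distortion}~\citep{PR06,survey}: the largest ratio between the social cost of an algorithm and the optimal one, over all metrics that agree with the rankings. For \emph{one-sided} matching, where agents rank items and the items report nothing, the distortion is $\Omega(\log n)$~\citep{ACR23}. That lower bound relies on the silence of the items, so it does not apply to the \emph{roommates} problem, where everyone ranks everyone else. Here the natural algorithm repeatedly pairs two agents who are closest to each other among those remaining. \citet{RT81} showed that the ratio of greedy matching is $\Theta(n^{\log_2(3/2)})$, or about $n^{0.585}$, and stable matchings obey the same bound~\citep{ELW15}. The classical heuristics with better ratios~\citep{Plaisted84,GW95} do arithmetic on distances. To our knowledge, the following question has remained open:
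\begin{center}
\em Do rankings suffice to approximate a minimum-cost perfect matching\\ within a constant factor in every metric space?
\end{center}
We show that they do.

Our starting point is the method of \emph{virtual distances}, which \citet{GKRSV26} used for facility assignment, following \citet{AFJV25}. The method converts the reports into a full-information instance, solves that instance, and transfers the guarantee to the true metric one agent at a time. In those works, the virtual distances are read off the known distances between facilities or alternatives. In our setting no distance is known, and both the construction of the virtual instance and the way it is solved have to change.

\subsection{Our Contribution}

Our main result is a deterministic polynomial-time algorithm with constant distortion for minimum-cost perfect matching, bipartite or not, when every point ranks all other points (Theorem~\ref{thm:main}). Table~\ref{tab:overview} places it among the known bounds. The constant that we prove is very large, and we have not tried to optimize it. We also show that no deterministic algorithm can guarantee a constant below $3$ (Theorem~\ref{thm:lower}).

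\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|l|l}
Problem & Information & Distortion\\\hline
Roommates & rankings & $O(n^{0.585})$~\citep{RT81}\\
 & & $\boldsymbol{\Theta(1)}$ (Thm.~\ref{thm:main})\\\hline
Bipartite matching & rankings of all points & $\boldsymbol{\Theta(1)}$ (Thm.~\ref{thm:main})\\\hline
Facility assignment & agent rankings & $\Omega(\log n)$~\citep{ACR23}, $O(n^{0.793})^\star$~\citep{CHHHR26}\\
 & top choices, facility distances & $3$~\citep{AZ21}\\
 & top choices, facility rankings & $\boldsymbol{\Theta(1)}$ (Cor.~\ref{cor:facility})
\end{tabular}
\caption{Distortion bounds for the social cost in general metrics. Bold entries are new. The upper bound marked $^\star$ is randomized, and the other upper bounds are deterministic.}
\label{tab:overview}
\end{table}

The proof has three steps. Rankings do not determine distances even approximately: if a metric $d$ agrees with them, then so does $\min\{d,\theta\}$ for every $\theta>0$. In Section~\ref{sec:virtual} we therefore construct a virtual metric $\vd$ with a one-sided guarantee. Seen from any point, the true distances grow no faster than the virtual ones, up to a constant factor. We say that the true metric is \emph{flatter} than $\vd$.

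An optimal matching for $\vd$ is not enough. It may use many short pairs to avoid one long pair, although the true metric charges the same for each of them. In Section~\ref{sec:scales} we revise the matching from the largest scale down to the smallest, charging a premium for every change. The result is within a constant factor of any other matching in every region and under every truncation of $\vd$. In Section~\ref{sec:constant} we show that every flatter metric is, up to constants, a sum of such local truncations.

Section~\ref{sec:facility} returns to facility assignment. \citet{GKRSV26} observed that, on a line, the order of the facilities can stand in for their distances. We show that ordinal information about the facilities suffices for constant distortion in every metric space.

\subsection{Related Work}

The distortion of minimum-cost one-sided matching was first studied by \citet{CFFHT24}, who analyzed serial dictatorships. \citet{ACR23} proved a deterministic upper bound of $O(n^2)$ and the $\Omega(\log n)$ lower bound. The best upper bound in the literature is the randomized $O(n^{\log_4 3})$ of \citet{CHHHR26}, which can be made deterministic at a polylogarithmic loss~\citep{HO26}. Constant bounds were known when the distances between facilities are given~\citep{AZ21,GKRSV26} and when the metric is a line~\citep{FGLRV25}. In the model where all points rank each other, \citet{AS16} obtained constant bounds for \emph{maximum}-weight matching, and \citet{GSS26} obtained distortion $O(\log\log n)$ for minimum spanning trees.

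Several of our tools have precedents. We use the chain lemma of \citet{Frink37}, and our graph of pairs resembles the hyperbolic fillings of metric geometry~\citep{BP03}. Being flatter is a form of quasisymmetry~\citep{TV80}. Solutions that are simultaneously good for all concave functions of a cost were studied in network design by \citet{GE03}; our concave function also varies with the location. Pricing new pairs higher than existing ones is the idea behind the online algorithm of \citet{Raghvendra16}. Finally, the decomposition in Section~\ref{sec:decomposition} is a localized version of the splitting of quasi-concave functions used in interpolation theory~\citep{BK91}. The proofs below are self-contained, apart from the existence of a polynomial-time algorithm for weighted matching~\citep{Edmonds65}.

\section{Preliminaries}\label{sec:prelim}

There is a set $P$ of $m$ \emph{points} with an unknown pseudometric $d$. Each $p\in P$ reports a strict ranking $\succ_p$ of $P$ in which $p$ comes first. The pseudometric is \emph{consistent} with the rankings: $q\succ_p q'$ implies $d(p,q)\le d(p,q')$.

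There is also a set $T$ of $n$ \emph{terminals}, each placed at a known point. A point may hold any number of terminals, and the distance between two terminals is the distance between their points. We treat two variants together:
\begin{itemize}
\item \emph{Non-bipartite:} $n$ is even, and any two terminals may be matched. The roommates problem is the case $T=P$.
\item \emph{Bipartite:} half of the terminals are red, half are blue, and only terminals of different colors may be matched.
\end{itemize}
A set of terminals is \emph{balanced} if it admits a perfect matching. A set of points is balanced if the set of terminals placed in it is. We write $\mu(v)$ for the partner of $v$ in a matching $\mu$. For a pseudometric $\rho$, let
\[
\SC_\rho(\mu)=\sum_{\{u,v\}\in\mu}\rho(u,v),
\]
and let $\OPT$ be the minimum of $\SC_d$ over perfect matchings. An algorithm sees the rankings and the placement of the terminals, and returns a perfect matching $\mu$. It has \emph{distortion} at most $\gamma$ if $\SC_d(\mu)\le\gamma\cdot\OPT$ on every instance and for every consistent $d$.

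A nonempty set $C\subseteq P$ is a \emph{cluster} if it is a prefix of the ranking of each of its members. The set $P$ and all singletons are clusters. Two clusters that share a point are prefixes of the same ranking, so one contains the other. Hence, for $m\ge2$, the maximal clusters other than $P$ partition $P$. We call them the \emph{parts} of $P$. They can be found in polynomial time by testing all prefixes.

\begin{lemma}\label{lem:split}
If all parts of $P$ are balanced, then some optimal matching has no pair that joins two different parts.
\end{lemma}

\begin{proof}
Let $o$ be optimal. In each part, the terminals that $o$ matches outside the part form a balanced set. Rematch them arbitrarily among themselves. If $u$ and $v$ are rematched to each other, then $d(u,v)\le d(u,o(u))$ and $d(u,v)\le d(v,o(v))$, because the part is a cluster. So $d(u,v)\le\frac12 d(u,o(u))+\frac12 d(v,o(v))$. Summing over the new pairs shows that the cost does not increase.
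\end{proof}

\section{Virtual Distances from Rankings}\label{sec:virtual}

In this section we construct the virtual metric, assuming $m\ge2$. A \emph{pair} is a two-element subset $e=\{p,q\}$ of $P$, and we write $d(e)=d(p,q)$. Let $C(e)$ be the smallest cluster that contains $e$, and let $B(p,q)$ be the prefix of $\succ_p$ that ends with $q$.

Define a directed graph whose vertices are the pairs. There is an arc from $\{p,q\}$ to every pair contained in $B(p,q)$ and to every pair contained in $B(q,p)$. All points of $B(p,q)$ are within distance $d(p,q)$ of $p$. Therefore, for every consistent $d$,
\begin{equation}\label{eq:double}
e\to e' \quad\text{implies}\quad d(e')\le 2\,d(e).
\end{equation}

\begin{lemma}\label{lem:reach}
The pairs reachable from $e$ are exactly the pairs contained in $C(e)$.
\end{lemma}

\begin{proof}
If $p$ and $q$ belong to a cluster, then so does all of $B(p,q)$. So no path from $e$ leaves $C(e)$.

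For the converse, let $R$ be the set of reachable pairs, including $e$. View $R$ as an undirected graph on the set $C$ of their endpoints. If $\{p,q\}\in R$, then $\{p,u\}\in R$ for every $u\in B(p,q)\setminus\{p\}$. By induction along paths from $e$, the graph $R$ is connected. If $\{p,q\},\{p,q'\}\in R$ and $q\succ_p q'$, then $\{q,q'\}\subseteq B(p,q')$, and so $\{q,q'\}\in R$. Hence $R$ is the complete graph on $C$. It follows that $B(p,q)\subseteq C$ for all distinct $p,q\in C$. Thus $C$ is a cluster containing $e$, and $C(e)\subseteq C$.
\end{proof}

For every cluster $C$ with $|C|\ge2$, fix a \emph{root pair} $t_C=\{p,q\}$, where $p\in C$ is arbitrary and $q$ is the last member of $C$ in $\succ_p$. Since $B(p,q)=C$, the root pair has an arc to every pair in $C$. Algorithm~\ref{alg:virtual} makes each pair as short as repeated use of \eqref{eq:double} allows relative to its root pair, and separates nested clusters by a large factor. By Lemma~\ref{lem:reach}, the quantity $\hop(e)$ in the algorithm is finite, and so it is less than $m^2$.

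\begin{algorithm}[h]
\caption{\VM}\label{alg:virtual}
\begin{algorithmic}[1]
\Require The rankings of $m\ge2$ points, and the number $n$ of terminals.
\Ensure A metric $\vd$ on $P$.
\For{each pair $e$}
\State $\hop(e)\gets$ the number of arcs on a shortest path from $e$ to $t_{C(e)}$.
\State $\ell(e)\gets\hop(e)+(2m^2+n)\,(m-|C(e)|)$.
\State $\delta(e)\gets2^{-\ell(e)}$.
\EndFor
\State \Return the shortest-path metric $\vd$ of the complete graph on $P$ with edge lengths $\delta$.
\end{algorithmic}
\end{algorithm}

We first show that taking shortest paths changes $\delta$ by only a constant factor. This is where we use that a point can compare \emph{any} two distances from itself.

\begin{lemma}\label{lem:frink}
For every pair $e$, we have $\delta(e)/4\le\vd(e)\le\delta(e)$.
\end{lemma}

\begin{proof}
Consider an arc $e\to e'$. Then $C(e')\subseteq C(e)$. If the two clusters are equal, then $\hop(e)\le\hop(e')+1$. Otherwise, $\ell(e)<\ell(e')$. In both cases $\delta(e')\le2\delta(e)$. For distinct $p,q,q'$, one of $\{p,q\}$ and $\{p,q'\}$ has an arc to $\{q,q'\}$. Setting $\delta(p,p)=0$, we obtain
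\begin{equation}\label{eq:quasi}
\delta(q,q')\le2\max\{\delta(p,q),\delta(p,q')\}\qquad\text{for all }p,q,q'\in P.
\end{equation}

The rest is the argument of \citet{Frink37}. Let $p_0,\dots,p_t$ be distinct points with $t\ge2$, and write $\delta_i=\delta(p_{i-1},p_i)$ and $D=\delta(p_0,p_t)$. We show by induction on $t$ that
\[
D\le2\delta_1+4(\delta_2+\dots+\delta_{t-1})+2\delta_t.
\]
This is immediate if $\delta_1\ge D/2$ or $\delta_t\ge D/2$, and by \eqref{eq:quasi} one of these holds when $t=2$. Otherwise, \eqref{eq:quasi} gives $\delta(p_1,p_t)\ge D/2$. Let $i$ be the largest index with $\delta(p_i,p_t)\ge D/2$, so that $1\le i\le t-2$. By \eqref{eq:quasi}, $\delta(p_0,p_{i+1})\ge D/2$, and hence $D\le\delta(p_0,p_{i+1})+\delta(p_i,p_t)$. Applying the induction hypothesis to both terms proves the claim.

Thus every path from $p_0$ to $p_t$ has length at least $D/4$. The inequality $\vd\le\delta$ is immediate.
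\end{proof}

\begin{definition}\label{def:flatter}
A metric $d$ on $P$ is \emph{flatter} than $\vd$ if, for all points $x,y,y'$ with $y\ne x$,
\[
d(x,y')\le16\cdot\max\left\{1,\frac{\vd(x,y')}{\vd(x,y)}\right\}\cdot d(x,y).
\]
\end{definition}

The \emph{spread} of a metric is the ratio of the largest to the smallest distance between distinct points. The restriction on the spread in the next theorem will be removed in Section~\ref{sec:general}.

\begin{theorem}\label{thm:flatter}
Every consistent metric $d$ with spread at most $2^{m^2+n}$ is flatter than the metric $\vd$ returned by \VM.
\end{theorem}

\begin{proof}
If $y'=y$ or $y'\succ_x y$, then $d(x,y')\le d(x,y)$ and we are done. So let $y\succ_x y'$, and write $e=\{x,y\}$ and $e'=\{x,y'\}$. By Lemma~\ref{lem:frink}, it suffices to show that
\begin{equation}\label{eq:steep}
d(e')\le4\cdot2^{\ell(e)-\ell(e')}\cdot d(e).
\end{equation}
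Since $e\subseteq B(x,y')$, we have $C(e)\subseteq C(e')$. We consider two cases.

\medskip\noindent
\textbf{Case 1: $C(e)\ne C(e')$.} Then $\ell(e)-\ell(e')\ge m^2+n$, and \eqref{eq:steep} follows from the bound on the spread.

\medskip\noindent
\textbf{Case 2: $C(e)=C(e')=C$.} Let $e=e_0\to\dots\to e_h=t_C$ be a shortest path, where $h=\hop(e)$. Extend it by the arc from $t_C$ to $e_{h+1}=e'$. Let $k$ be the first index such that $e_k$ contains a point $u$ with $u=y'$ or $y'\succ_x u$. Then $1\le k\le h+1$.

By the choice of $k$, we have $e_{k-1}\subseteq B(x,y')$, so there is an arc $e'\to e_{k-1}$. Hence $\hop(e')\le1+h-(k-1)$, which means that $k\le\ell(e)-\ell(e')+2$.

Let $r_i$ be the larger of the distances from $x$ to the two points of $e_i$, so that $r_0=d(e)$. Both points of $e_{i+1}$ are within distance $d(e_i)$ of a point of $e_i$, and $d(e_i)\le2^id(e)$ by \eqref{eq:double}. Thus $r_{i+1}\le r_i+2^id(e)$, which gives $r_k\le2^kd(e)$. Finally, $d(e')\le d(x,u)\le r_k$, and \eqref{eq:steep} follows.
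\end{proof}

\section{Matching with Virtual Distances at All Scales}\label{sec:scales}

In this section, all distances are measured in a known metric $\vd$ on $P$, and $m\ge2$. For $S\subseteq T$, let $N(S,r)$ be the set of terminals within distance $r$ of some member of $S$.

For an integer $k$, a \emph{$k$-matching} is a possibly partial matching whose pairs all have length less than $2^k$. The \emph{status} of a terminal in a $k$-matching $\xi$ is its partner, or ``unmatched''. Its \emph{load} $\lambda_k(\xi,v)$ is $\vd(v,\xi(v))$ if it is matched, and $2^k$ otherwise. For a perfect matching $\mu$, let $\mu|_k$ be the $k$-matching formed by its pairs of length less than $2^k$, and put
\[
\lambda_k(\mu,v)=\lambda_k(\mu|_k,v)=\min\{\vd(v,\mu(v)),2^k\}.
\]
The load of a set of terminals is the sum of the loads of its members.

Algorithm~\ref{alg:scale} maintains a perfect matching and goes through the scales in decreasing order. At each scale it finds the cheapest $k$-matching, where a terminal that changes its status pays nine times its load. It then completes this $k$-matching along the pairs of the previous matching.

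\begin{algorithm}[h]
\caption{\SM}\label{alg:scale}
\begin{algorithmic}[1]
\Require A metric $\vd$ on $P$, and the terminals $T$.
\Ensure A perfect matching.
\State $k_{\max}\gets$ the least $k$ such that all distances are at most $2^k$.
\State $k_{\min}\gets$ the greatest $k$ such that all positive distances exceed $91\cdot2^k$.
\State $\mu_{k_{\max}+1}\gets$ any perfect matching.
\For{$k=k_{\max},k_{\max}-1,\dots,k_{\min}$}
\State Let the \emph{price} of $v$ in a $k$-matching $\xi$ be $\lambda_k(\xi,v)$ if $v$ has the same status in $\xi$ as in $\mu_{k+1}|_k$, and $9\lambda_k(\xi,v)$ otherwise.
\State $\xi_k\gets$ a $k$-matching of minimum total price.
\State $\mu_k\gets\xi_k$, together with the pair of ends of each path component of $\xi_k\cup\mu_{k+1}$.
\EndFor
\State \Return $\mu_{k_{\min}}$.
\end{algorithmic}
\end{algorithm}

Computing $\xi_k$ is a maximum-weight matching problem, in which the weight of a pair is the amount its two terminals save compared with being unmatched. In the last step of the loop, $\xi_k\cup\mu_{k+1}$ is viewed as a multigraph. The ends of its path components are exactly the terminals that $\xi_k$ leaves unmatched. Each path starts and ends with a pair of $\mu_{k+1}$, so it has an odd number of edges, and in the bipartite variant its ends have different colors. Hence $\mu_k$ is a perfect matching.

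We record two properties of this step. First, for every terminal $v$,
\begin{equation}\label{eq:load}
\lambda_k(\mu_k,v)\le\lambda_k(\xi_k,v).
\end{equation}
Second, the triangle inequality along the paths gives, for every pseudometric $\rho$,
\begin{equation}\label{eq:complete}
\SC_\rho(\mu_k)\le\SC_\rho(\mu_{k+1})+2\,\SC_\rho(\xi_k\setminus\mu_{k+1}).
\end{equation}

The next lemma turns the global optimality of $\xi_k$ into a local guarantee.

\begin{lemma}\label{lem:local}
Let $\zeta$ be a $k$-matching, and let $\Delta$ be the set of terminals whose statuses in $\xi_k$ and $\zeta$ differ. Let $p$ and $q$ denote the prices at scale $k$ in $\xi_k$ and $\zeta$, respectively. For every $S\subseteq T$,
\[
p(S\cap\Delta)\le3\,q\big(N(S,45\cdot2^k)\cap\Delta\big).
\]
\end{lemma}

\begin{proof}
Write $\theta=2^k$, and note that every price is at most $9\theta$. The symmetric difference of $\xi_k$ and $\zeta$ consists of alternating paths and cycles, whose vertex sets partition $\Delta$. Switching to $\zeta$ on one component $U$ gives a $k$-matching, so the optimality of $\xi_k$ implies $p(U)\le q(U)$.

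Now let $I$ be a set of consecutive terminals in a component. Consider the $k$-matching formed by the pairs of $\zeta$ inside $I$ and the pairs of $\xi_k$ disjoint from $I$. At most two edges of the component leave $I$, and each leaves one additional terminal unmatched. All other terminals have their status from $\zeta$ if they are in $I$, and from $\xi_k$ if they are not. By optimality,
\begin{equation}\label{eq:segment}
p(I)\le q(I)+18\theta.
\end{equation}
Moreover, the length of an edge is at most the price of either endpoint in the matching that contains the edge. So $I$ has diameter at most $(p(I)+q(I))/2$.

We partition each component $U$ into \emph{blocks} of consecutive terminals. If $p(U)+q(U)<36\theta$, then $U$ is a single block. Otherwise, we walk along $U$, close a block as soon as its value of $p+q$ reaches $36\theta$, and merge any remainder into the last block. A terminal contributes at most $18\theta$, so each such block satisfies $36\theta\le p(I)+q(I)\le90\theta$. For these blocks, \eqref{eq:segment} gives $p(I)\le q(I)+(p(I)+q(I))/2$.

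Hence every block satisfies $p(I)\le3q(I)$ and has diameter at most $45\theta$. The lemma follows by summing over the blocks that meet $S$.
\end{proof}

\begin{theorem}\label{thm:scales}
Let $\mu$ be the output of \SM. For every perfect matching $o$, every integer $K$ and every $S\subseteq T$,
\[
\lambda_K(\mu,S)\le108\cdot\lambda_K\big(o,N(S,91\cdot2^K)\big).
\]
\end{theorem}

\begin{proof}
For $K>k_{\max}$, the loads are the same as at $k_{\max}$, and the neighborhood is no smaller. For $K<k_{\min}$, the neighborhood is the same as at $k_{\min}$, and all loads are scaled by $2^{K-k_{\min}}$. So we may assume that $k_{\min}\le K\le k_{\max}$ and $S\ne\varnothing$. Define
\[
g(v)=\max\{0,\,2^K-\vd(v,S)\},\qquad\rho(u,v)=\min\{\vd(u,v),\,g(u)+g(v)\}.
\]
Since $g$ is nonnegative and $1$-Lipschitz, $\rho$ is a pseudometric. For $v\in S$ we have $\rho(v,\mu(v))\ge\lambda_K(\mu,v)$, and so
\begin{equation}\label{eq:end}
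\lambda_K(\mu,S)\le2\,\SC_\rho(\mu).
\end{equation}
Let $S_k=N(S,2^K+90\cdot2^k)$. Each $S_k$ contains all terminals with $g(v)>0$, and $N(S_{k-1},45\cdot2^k)\subseteq S_k$. For $k_{\min}\le k\le K$, we use the potential
\[
\Psi_k=\SC_\rho(\mu_k)+\lambda_k(\mu_k,S_{k-1}).
\]

\medskip\noindent
\textbf{The potential is small at scale $K$.} For a pair $\{u,v\}$ of $\mu_K$, the value $\rho(u,v)$ is at most the total load at scale $K$ of those endpoints at which $g$ is positive. Thus $\Psi_K\le2\lambda_K(\mu_K,S_{K-1})$.

Apply Lemma~\ref{lem:local} to $\zeta=o|_K$ and the set $S_{K-1}$. The prices $p$ and $q$ agree outside $\Delta$, and every price is between one and nine times the load. With \eqref{eq:load}, this gives
\[
\lambda_K(\mu_K,S_{K-1})\le p(S_{K-1})\le3\,q(S_K)\le27\,\lambda_K(o,S_K).
\]
Hence $\Psi_K\le54\,\lambda_K(o,S_K)$.

\medskip\noindent
\textbf{The potential does not grow at smaller scales.} Let $k_{\min}\le k<K$. Apply Lemma~\ref{lem:local} to $\zeta=\mu_{k+1}|_k$ and the set $S_{k-1}$, and write
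\[
X=\lambda_k(\xi_k,S_{k-1}\cap\Delta),\qquad Y=\lambda_k(\mu_{k+1},S_k\cap\Delta).
\]
Terminals of $\Delta$ pay nine times their load in $\xi_k$ and exactly their load in $\zeta$. So the lemma gives $9X\le3Y$.

A pair of $\xi_k\setminus\mu_{k+1}$ has both endpoints in $\Delta$. If its $\rho$-length is positive, then one endpoint lies in $S_{k-1}$, and the $\rho$-length is at most the load of that endpoint in $\xi_k$. By \eqref{eq:complete},
\[
\SC_\rho(\mu_k)\le\SC_\rho(\mu_{k+1})+2X.
\]
Terminals outside $\Delta$ have the same load in $\xi_k$ and $\zeta$. By \eqref{eq:load},
\[
\lambda_k(\mu_k,S_{k-1})\le X+\lambda_k(\mu_{k+1},S_k\setminus\Delta)\le X-Y+\lambda_{k+1}(\mu_{k+1},S_k).
\]
Adding the two inequalities gives $\Psi_k\le\Psi_{k+1}+3X-Y\le\Psi_{k+1}$.

\medskip
Consequently, $\SC_\rho(\mu)\le\Psi_{k_{\min}}\le\Psi_K\le54\,\lambda_K(o,S_K)$. Since $S_K=N(S,91\cdot2^K)$, the theorem follows from \eqref{eq:end}.
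\end{proof}

We will use the theorem in a weighted form. For functions $a_k:P\to\mathbb R_{\ge0}$, one for each $k\in\mathbb Z$, define
\[
a_k^+(x)=\max\{a_k(y):\vd(x,y)\le91\cdot2^k\}.
\]
Applying Theorem~\ref{thm:scales} to $S=\{v\in T:a_k(v)>\tau\}$ and integrating over $\tau\ge0$ gives the following.

\begin{corollary}\label{cor:weighted}
For every perfect matching $o$ and every integer $k$, the output $\mu$ of \SM\ satisfies
\[
\sum_{v\in T}a_k(v)\lambda_k(\mu,v)\le108\sum_{v\in T}a_k^+(v)\lambda_k(o,v).
\]
\end{corollary}

\section{Constant Distortion for Arbitrary Metrics}\label{sec:constant}

We now connect the two previous sections. In Section~\ref{sec:decomposition}, we express a flatter metric through weights to which Corollary~\ref{cor:weighted} applies. The full algorithm is in Section~\ref{sec:general}, and the lower bound is in Section~\ref{sec:lower}.

\subsection{Decomposing a Flatter Metric}\label{sec:decomposition}

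Let $d$ be a metric that is flatter than $\vd$. The \emph{profile} of a point $x$ is the function
\[
\varphi(x,r)=\max_{y\ne x}\ d(x,y)\cdot\min\left\{1,\frac{r}{\vd(x,y)}\right\},\qquad r\ge0.
\]
It estimates the true length of a pair at $x$ whose virtual length is $r$.

\begin{lemma}\label{lem:profile}
The profiles have the following properties.
\begin{enumerate}
\item[(a)] For $r>0$, $\varphi(x,r)$ is positive and nondecreasing in $r$, and $\varphi(x,r)/r$ is nonincreasing.
\item[(b)] For all $x$ and $y$, $d(x,y)\le\varphi(x,\vd(x,y))\le16\,d(x,y)$.
\item[(c)] If $r>0$, $t\ge1$ and $\vd(x,x')\le tr$, then $\varphi(x',r)\le3t\,\varphi(x,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (a) holds for each term of the maximum. In (b), the first inequality comes from the term of $y$, and the second is a restatement of Definition~\ref{def:flatter}.

For (c), first let $t=1$. Take $y\ne x'$ and put $r'=\vd(x',y)$. By (a) and (b),
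\[
d(x',y)\le d(x,x')+d(x,y)\le\varphi(x,r)+\varphi(x,r+r')\le(2+r'/r)\,\varphi(x,r).
\]
Multiplying by $\min\{1,r/r'\}$ gives at most $3\varphi(x,r)$, as required. For general $t$, we have $\varphi(x',r)\le\varphi(x',tr)\le3\varphi(x,tr)\le3t\,\varphi(x,r)$.
\end{proof}

A single profile is easily approximated by a combination of the truncations $\min\{r,2^k\}$. The difficulty is that neighboring points must use compatible combinations, because Corollary~\ref{cor:weighted} replaces $a_k$ by $a_k^+$. Fix the constants
\[
A=6\cdot91=546,\qquad c=22,\qquad G=2^{c+1}A,
\]
and note that $2^{c-1}\ge4A^2$.

\begin{lemma}\label{lem:decompose}
There are functions $a_k:P\to\mathbb R_{\ge0}$, for $k\in\mathbb Z$, such that for all $x\in P$ and $r\ge0$,
\[
\varphi(x,r)\le2G\sum_ka_k(x)\min\{r,2^k\}
\qquad\text{and}\qquad
\sum_ka_k^+(x)\min\{r,2^k\}\le48G\,\varphi(x,r).
\]
\end{lemma}

\begin{proof}
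Write $(y,j)\sqsubseteq(x,k)$ if $\vd(x,y)\le182\,(2^k-2^j)$. This relation is reflexive and transitive, and it implies $j\le k$. Define envelopes of the value and the slope of the profiles by
\[
V(x,k)=\sup_{(y,j)\sqsubseteq(x,k)}\varphi(y,2^j),
\qquad
W(x,k)=\sup_{(x,k)\sqsubseteq(y,j)}\frac{\varphi(y,2^j)}{2^j}.
\]
By transitivity, $V$ is nondecreasing and $W$ is nonincreasing along $\sqsubseteq$. In particular, this holds as $k$ increases with $x$ fixed. Our weights are
\[
a_k(x)=\min\left\{\frac{V(x,k+c)-V(x,k)}{2^k},\ W(x,k)-W(x,k+c)\right\}\ge0.
\]

Fix $x$, and abbreviate $f_k=\varphi(x,2^k)$, $s_k=f_k/2^k$, $V_k=V(x,k)$, $W_k=W(x,k)$ and $a_k=a_k(x)$. If $(y,j)\sqsubseteq(x,k)$, then Lemma~\ref{lem:profile}(a) and (c) give $\varphi(y,2^j)\le\varphi(y,2^k)\le Af_k$. If $(x,k)\sqsubseteq(y,j)$, they give $\varphi(y,2^j)/2^j\le As_j\le As_k$. Hence
\begin{equation}\label{eq:envelopes}
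f_k\le V_k\le Af_k,\qquad s_k\le W_k\le As_k.
\end{equation}
The lemma is trivial for $r=0$. Otherwise, let $j$ be the integer with $2^j\le r<2^{j+1}$, so that $f_j\le\varphi(x,r)\le2f_j$.

\medskip\noindent
\textbf{The second inequality.} If $\vd(x,y)\le91\cdot2^k$, then $(x,k-1)\sqsubseteq(y,k)$ and $(y,k+c)\sqsubseteq(x,k+c+1)$. Therefore
\[
2^ka_k^+(x)\le V_{k+c+1}-V_{k-1}\qquad\text{and}\qquad a_k^+(x)\le W_{k-1}-W_{k+c+1}.
\]
We use the first bound for $k\le j$ and the second for $k>j$. Both sums telescope, with each increment counted at most $c+2=24$ times. By \eqref{eq:envelopes},
\[
\sum_ka_k^+(x)\min\{r,2^k\}\le24\,V_{j+c+1}+24\cdot2^{j+1}W_j\le24\,(G+2A)f_j\le48G\,\varphi(x,r).
\]

\medskip\noindent
\textbf{The first inequality.} It suffices to prove that
\begin{equation}\label{eq:cover}
\sum_ka_k\min\{2^j,2^k\}\ge f_j/G.
\end{equation}
Call a scale $k$ \emph{flat} if $s_{k+c-1}<s_k/(2A)$, and \emph{steep} otherwise. The profile is linear near $0$ and constant for large $r$. So all sufficiently small scales are steep, and all sufficiently large scales are flat.

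If $k$ is steep, then $f_{k+c-1}\ge2^{c-1}f_k/(2A)\ge2Af_k$. By \eqref{eq:envelopes}, $V_{k+c}-V_k\ge Af_k\ge2^kW_k$. Thus the minimum in the definition of $a_k$ is attained by the second term:
\begin{equation}\label{eq:steepscale}
a_k=W_k-W_{k+c}.
\end{equation}
If $k$ is flat, then \eqref{eq:envelopes} gives
\begin{equation}\label{eq:drop}
W_{k+c-1}\le s_k/2.
\end{equation}
So $2^k(W_k-W_{k+c})\ge f_k/2$, while $V_{k+c}-V_k\le2^cAf_k=Gf_k/2$. Thus, for flat $k$,
\begin{equation}\label{eq:flatscale}
2^ka_k\ge(V_{k+c}-V_k)/G\ge(V_{k+1}-V_k)/G.
\end{equation}
We now consider two cases.
\begin{itemize}
\item \emph{The scale $j$ is steep.} Let $i$ be the smallest flat scale above $j$. By \eqref{eq:steepscale}, the monotonicity of $W$, and \eqref{eq:drop},
\[
\sum_{k=j}^{i-1}a_k\ge W_j-W_{i+c-1}\ge s_j-s_i/2\ge s_j/2.
\]
These scales contribute at least $2^js_j/2=f_j/2$ to the sum in \eqref{eq:cover}.

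\item \emph{The scale $j$ is flat.} Let $i$ be the largest steep scale below $j$, so that $i+1,\dots,j$ are flat. By \eqref{eq:steepscale} at $i$ and \eqref{eq:drop} at $i+1$,
\[
2^ia_i\ge2^i(W_{i+1}-W_{i+c})\ge2^is_{i+1}/2=f_{i+1}/4\ge V_{i+1}/G.
\]
By \eqref{eq:flatscale}, $\sum_{k=i+1}^j2^ka_k\ge(V_{j+1}-V_{i+1})/G$. Together, these scales contribute at least $V_{j+1}/G\ge f_j/G$.
\end{itemize}
This proves \eqref{eq:cover} and the lemma.
\end{proof}

\subsection{Upper Bound for General Instances}\label{sec:general}

Our main algorithm splits the instance as long as all parts are balanced. When it cannot split further, it runs \SM\ on the virtual distances. See Algorithm~\ref{alg:main}.

\begin{algorithm}[h]
\caption{\RM}\label{alg:main}
\begin{algorithmic}[1]
\Require The rankings of the points $P$, and the terminals $T$.
\Ensure A perfect matching.
\If{$m=1$ or $T=\varnothing$}
\State \Return any perfect matching.
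\EndIf
\If{all parts of $P$ are balanced}
\State \Return the union of the outputs of \RM\ on the parts, with the rankings restricted to each part.
\EndIf
\State $\vd\gets$ the output of \VM.
\State \Return the output of \SM\ on $\vd$ and $T$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
\RM\ runs in polynomial time and has distortion at most an absolute constant $\gamma$, in both the non-bipartite and the bipartite variant. One can take $\gamma=10^{25}$.
\end{theorem}

\begin{proof}
The recursion visits fewer than $2m$ clusters. The integers $\ell(e)$ are polynomially bounded in $m$ and $n$. Hence the virtual distances have polynomially many bits, and \SM\ solves polynomially many weighted matching problems.

For the distortion we use induction on $m$. If $m=1$ or $T=\varnothing$, the cost is zero. If all parts are balanced, the bound follows from Lemma~\ref{lem:split} and the induction hypothesis.

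Suppose that some part is not balanced. Let $\mu$ be the output and $o$ an optimal matching. Then $o$ matches two terminals in different parts, and their points form a pair $e$ with $C(e)=P$. By Lemma~\ref{lem:reach} and \eqref{eq:double}, every distance is at most $2^{m^2}d(e)\le2^{m^2}\OPT$. In particular, we are done if $\OPT=0$.

Otherwise, let $d'$ be obtained from $d$ by adding $\OPT/n$ to the distance between any two distinct points. This is a consistent metric, and its spread is at most $n2^{m^2}+1\le2^{m^2+n}$. By Theorem~\ref{thm:flatter}, $d'$ is flatter than $\vd$. Let $\varphi$ be its profile, and let $a_k$ be the weights of Lemma~\ref{lem:decompose}. Then
\begin{align*}
2\,\SC_{d'}(\mu)
&\le\sum_{v\in T}\varphi\big(v,\vd(v,\mu(v))\big)&&\text{(Lemma~\ref{lem:profile}(b))}\\
&\le2G\sum_k\sum_{v\in T}a_k(v)\lambda_k(\mu,v)&&\text{(Lemma~\ref{lem:decompose})}\\
&\le216\,G\sum_k\sum_{v\in T}a_k^+(v)\lambda_k(o,v)&&\text{(Corollary~\ref{cor:weighted})}\\
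&\le216\cdot48\,G^2\sum_{v\in T}\varphi\big(v,\vd(v,o(v))\big)&&\text{(Lemma~\ref{lem:decompose})}\\
&\le216\cdot48\cdot16\,G^2\cdot2\,\SC_{d'}(o)&&\text{(Lemma~\ref{lem:profile}(b)).}
\end{align*}
Finally, $\SC_d(\mu)\le\SC_{d'}(\mu)$, and $\SC_{d'}(o)\le\frac32\OPT$ because $o$ has $n/2$ pairs. The distortion is therefore at most $\frac32\cdot216\cdot48\cdot16\,G^2<10^{25}$.
\end{proof}

\subsection{Lower Bound}\label{sec:lower}

The rankings do force some loss, even on a familiar bad instance for greedy matching.

\begin{theorem}\label{thm:lower}
For every even $n\ge4$, every deterministic algorithm for the roommates problem has distortion at least $3-8/n$.
\end{theorem}

\begin{proof}
Let $n=2s$ and $P=T=\{1,\dots,2s\}$. Call the $s-1$ pairs $\{2,3\},\{4,5\},\dots,\{2s-2,2s-1\}$ \emph{special}. Each agent $i$ ranks the others by $|i-j|$, and breaks ties in favor of her special partner if she has one. Two pseudometrics are consistent with these rankings:
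\begin{itemize}
\item $d_1(i,j)=|i-j|$, for which $\OPT=s$;
\item $d_2$, which is $0$ on the special pairs and $1$ on all other pairs, and for which $\OPT=1$.
\end{itemize}
If the output has at least three pairs that are not special, its ratio under $d_2$ is at least $3$. Otherwise, it contains $s-2$ special pairs, and the four remaining agents are $1$, $2i$, $2i+1$ and $2s$ for some $i$. Any matching of these four costs at least $2s-2$ under $d_1$. The ratio under $d_1$ is then at least $(3s-4)/s=3-8/n$.
\end{proof}

\section{A Note on Facility Assignment}\label{sec:facility}

In the facility assignment problem~\citep{GKRSV26}, $n$ agents must be assigned to facilities whose capacities sum to $n$, and the cost is the total distance from the agents to their facilities. Distortion $3$ is achievable when the distances between the facilities are known~\citep{AZ21}, while the rankings of the agents alone force $\Omega(\log n)$~\citep{ACR23}. Theorem~\ref{thm:main} shows that this gap does not depend on the numerical values of the distances.

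\begin{corollary}\label{cor:facility}
Suppose that each agent $i$ reports a closest facility $\fav_i$, and that each facility ranks the other facilities by distance. Then a deterministic polynomial-time algorithm has distortion at most $2\gamma+1$ in every metric space.
\end{corollary}

\begin{proof}
We move the agents to their top choices, as in~\citep{AZ21}. Let $P$ be the set of facilities. Place a red terminal at $\fav_i$ for each agent $i$, and a blue terminal at each facility for each unit of its capacity. Run \RM, and assign agent $i$ to the facility $\mu_i$ that holds the partner of her terminal.

Let $(o_i)_i$ be an optimal assignment. Since $d(i,\fav_i)\le d(i,o_i)$, we have $d(\fav_i,o_i)\le2d(i,o_i)$. Hence
\[
\sum_id(i,\mu_i)\le\sum_id(i,\fav_i)+\gamma\sum_id(\fav_i,o_i)\le(2\gamma+1)\sum_id(i,o_i).\qedhere
\]
\end{proof}

\section{Conclusion and Future Directions}

We showed that when all points rank each other, the rankings determine a perfect matching whose cost is within a constant factor of the optimum in every consistent metric. The best constant remains open, and the gap between Theorems~\ref{thm:main} and~\ref{thm:lower} is wide. Most of our loss occurs in Lemma~\ref{lem:decompose}, which is used only in the analysis.

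Our results do not cover the two-sided model in which each side ranks only the opposite side. Inequality~\eqref{eq:quasi} needs a point to compare its distances to any two others, and we do not know whether constant distortion is possible without this. Finally, Theorem~\ref{thm:flatter} makes no reference to matchings. It would be interesting to apply the same virtual distances to other problems with ordinal input, such as Steiner forest.

\end{document}
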